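\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\newcommand{\eps}{\varepsilon}
\newcommand{\Etree}{\mathsf E}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title{Polynomial $\chi$-boundedness beyond $P_5$: excluding the bird}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bird is the six-vertex graph obtained from the bull by lengthening one horn. We prove that a bird-free graph $G$ satisfies $\chi(G)\le\omega(G)^{\lceil\log_2t\rceil+6}$ if its triangle-free induced subgraphs are $t$-colourable. The exponent is optimal up to the additive constant. This is a common generalisation of Nguyen's polynomial bound for $P_5$-free graphs and Hajebi's bound for bull-free graphs. The proof rests on a transfer theorem, valid for all graphs, that reduces polynomial $\chi$-boundedness to prime graphs with a short path attached.
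\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{History and the main result}
Graphs are finite and have no loops or parallel edges, and logarithms are binary. We write $\chi(G)$, $\omega(G)$ and $\alpha(G)$ for the chromatic, clique and stability numbers of $G$. A graph is {\em $H$-free} if none of its induced subgraphs is isomorphic to $H$, and $P_k$ is the path on $k$ vertices. A class is {\em hereditary} if it is closed under taking induced subgraphs. It is {\em $\chi$-bounded} if its members satisfy $\chi\le f(\omega)$ for some function $f$, and {\em polynomially $\chi$-bounded} if $f$ can be chosen to be a polynomial.

Gy\'arf\'as~\cite{gyarfas} showed that $P_5$-free graphs are $\chi$-bounded and asked how fast $f$ must grow. His bound was exponential. Scott, Seymour and Spirkl~\cite{sss} lowered it to a quasi-polynomial, and Nguyen~\cite{nguyen} then proved the following.

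\begin{theorem}[Nguyen]\label{thm:nguyen}
For some constant $d$, all $P_5$-free graphs $G$ satisfy $\chi(G)\le\omega(G)^d$.
\end{theorem}

Huang and Zhou~\cite{hz} have since extended this to $P_7$-free graphs. Both proofs use Erd\H os--Hajnal theorems for paths and give very large exponents.

We extend Theorem~\ref{thm:nguyen} in another direction, to graphs that may contain arbitrary induced trees. Bria\'nski, Davies and Walczak~\cite{bdw} showed that a $\chi$-bounded hereditary class need not be polynomially $\chi$-bounded. This led Chudnovsky, Cook, Davies and Oum~\cite{ccdo} to call a class {\em Pollyanna} if its intersection with every $\chi$-bounded hereditary class is polynomially $\chi$-bounded. Given the theorem of Gy\'arf\'as, Theorem~\ref{thm:nguyen} says exactly that the $P_5$-free graphs form a Pollyanna class.

Another Pollyanna class found in~\cite{ccdo} is that of bull-free graphs. (The {\em bull} is a triangle with pendant edges, its {\em horns}, at two of its vertices.) Let $\tau(G)$ be the largest chromatic number of a triangle-free induced subgraph of $G$. Hajebi~\cite{hajebi} sharpened the result on the bull as follows.

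\begin{theorem}[Hajebi]\label{thm:hajebi}
For $t\ge2$, every bull-free graph $G$ with $\tau(G)\le t$ satisfies $\chi(G)\le\omega(G)^{O(\log t)}$.
\end{theorem}

The {\em bird} consists of an induced path $p_1\text-p_2\text-p_3\text-p_4\text-p_5$ and a sixth vertex adjacent to exactly $p_3$ and $p_4$. It contains both $P_5$ and the bull as induced subgraphs. Our main result is the following.

\begin{theorem}\label{thm:bird}
For every integer $t\ge1$, every bird-free graph $G$ with $\tau(G)\le t$ satisfies
\[\chi(G)\le\omega(G)^{\ceil{\log t}+6}.\]
\end{theorem}

Some hypothesis on $\tau$ is needed, since all triangle-free graphs are bird-free. No exponent smaller than $\log t$ is possible, even for bull-free graphs (Proposition~\ref{prop:lower}). Thus the theorem determines the best exponent up to an additive constant, for every $t$.

Theorem~\ref{thm:bird} contains Theorem~\ref{thm:hajebi}. It also contains Theorem~\ref{thm:nguyen}, because $P_k$-free graphs have $\tau\le k-2$ when $k\ge4$~\cite{ghm}. More generally, $\tau$ is bounded in every $\chi$-bounded hereditary class, and so we obtain:

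\begin{corollary}\label{cor:polly}
Every $\chi$-bounded hereditary class that does not contain the bird is polynomially $\chi$-bounded. In other words, the bird-free graphs form a Pollyanna class.
\end{corollary}

For example, bird-free graphs with no induced odd cycle of length at least five satisfy $\chi\le\omega^7$. Bird-free $P_k$-free graphs satisfy $\chi\le\omega^{\ceil{\log k}+6}$.

\subsection{A transfer theorem for arbitrary graphs}
A vertex outside a set $X$ is {\em mixed} on $X$ if it has both a neighbour and a nonneighbour in $X$. A {\em module} is a nonempty vertex set on which no vertex is mixed. A graph is {\em prime} if it has at least four vertices and its only modules are its singletons and its whole vertex set. Chudnovsky, Penev, Scott and Trotignon~\cite{cpst} proved that closure under substitution preserves polynomial $\chi$-boundedness of hereditary classes. Hence it is enough to bound the prime members of a hereditary class and their induced subgraphs. We show that one may restrict attention to prime graphs of a special kind.

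Let $X\subset V(G)$ and $z\in V(G)\setminus X$. A {\em tail of $z$ over $X$} is an induced path $z\text-z'\text-z''$ disjoint from $X$ such that $z'$ and $z''$ have no neighbour in $X$. A {\em tethered subgraph} of $G$ is a prime induced subgraph $F$ such that some vertex mixed on $V(F)$ has a tail over $V(F)$.

\begin{theorem}\label{thm:general}
Let $c\ge1$ be an integer and let $G$ be a graph. If $\chi(H)\le\omega(H)^c$ for every induced subgraph $H$ of every tethered subgraph of $G$, then $\chi(G)\le\omega(G)^{c+4}$.
\end{theorem}

A vertex mixed on a connected set is mixed on one of its edges, and this edge together with a tail induces $P_5$. So $P_5$-free graphs have no tethered subgraphs, and Theorem~\ref{thm:nguyen} is a case in which the hypothesis of Theorem~\ref{thm:general} is vacuous. Our proof does not use Theorem~\ref{thm:nguyen}, Theorem~\ref{thm:hajebi}, or any Erd\H os--Hajnal result.

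The method also applies to the tree $\Etree$ obtained from $P_5$ by attaching a leaf to its middle vertex. Huang, Ju and Zhou~\cite{hjz} proved that $\Etree$ and the bird have the Erd\H os--Hajnal property. For $\Etree$ we obtain a $\chi$-bound with a small exponent and no further hypothesis.

\begin{theorem}\label{thm:e}
Every $\Etree$-free graph $G$ satisfies $\chi(G)\le\omega(G)^4$.
\end{theorem}

\section{Preliminaries and proof overview}\label{sec:overview}
We write $N(x)$ for the neighbourhood of a vertex $x$, $G[X]$ for the subgraph induced on $X$, and $G\setminus X$ for $G[V(G)\setminus X]$. Two disjoint sets are {\em complete} to each other if all edges between them are present, and {\em anticomplete} if none is. The {\em anticomponents} of a graph are the components of its complement. Components and anticomponents are identified with their vertex sets.

A {\em weighting} of $G$ is a map $v\colon V(G)\to\{0,1,2,\ldots\}$. We put $v(Q):=\sum_{x\in Q}v(x)$, and we let $\omega_v(X)$ be the maximum of $v(Q)$ over the cliques $Q\subset X$, with $\omega_v(G):=\omega_v(V(G))$. A {\em $v$-colouring} gives each vertex $x$ a set of $v(x)$ colours, so that adjacent vertices receive disjoint sets. Products and powers of weightings are taken pointwise.

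For an integer $c\ge1$, we say that $G$ {\em has exponent $c$} if, for every weighting $v$, it has a $v^c$-colouring with at most $\omega_v(G)^c$ colours. This implies $\chi(G)\le\omega(G)^c$. Since zero weights are allowed, the property passes to induced subgraphs. All our upper bounds come from the following result.

\begin{theorem}\label{thm:main}
If every tethered subgraph of $G$ has exponent $c$, then $G$ has exponent $c+2$.
\end{theorem}

In particular, $P_5$-free graphs have exponent $3$. The next three lemmas verify the hypothesis in the other cases we need.

\begin{lemma}\label{lem:weights}
Let $c\ge1$ be an integer. If $\chi(H)\le\omega(H)^c$ for every induced subgraph $H$ of a graph $F$, then $F$ has exponent $c+2$.
\end{lemma}

\begin{lemma}\label{lem:bird}
Every tethered subgraph of a bird-free graph $G$ with $\tau(G)\le t$ has exponent $\ceil{\log t}+4$.
\end{lemma}

\begin{lemma}\label{lem:e}
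Every tethered subgraph of an $\Etree$-free graph has exponent $2$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:bird}, \ref{thm:general} and~\ref{thm:e}, assuming the four statements above]
Combine Theorem~\ref{thm:main} with Lemmas~\ref{lem:bird}, \ref{lem:weights} and~\ref{lem:e}, respectively.
\end{proof}

\subsection{Pooling palettes}
The proof of Theorem~\ref{thm:main} starts from an argument of Wagon~\cite{wagon}. He fixes a maximum clique $K$ and considers the common nonneighbours of each pair of vertices of $K$. Scott, Seymour and Spirkl~\cite{sss} also analyse nonneighbours of a clique in their work on $P_5$, and modular decomposition is used in~\cite{hz}.

We give each pair a palette of colours. After certain modules are contracted, the common nonneighbourhood of the pair is built from tethered subgraphs and is easy to colour. The modules themselves are unrestricted, and one palette is too small for them. However, a module containing a large clique has many nonneighbours in $K$, by the maximality of $K$. Either these vertices are anticomplete to the whole module, which can then pool the palettes of many pairs, or they expose smaller modules that have palettes of their own. We measure the balance between these two effects by a deficiency. Using one weighting for the deficiency and a second for the palettes lets the induction run with no loss.

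\subsection{Moving a tail through a prime graph}
In a bird-free or $\Etree$-free graph, the neighbourhood of a vertex with a tail splits into modules. Inside a prime graph it is therefore a stable set or a clique, respectively. Each of its vertices in turn has a tail over the rest of the prime graph, so the restriction spreads. This is the source of Lemmas~\ref{lem:bird} and~\ref{lem:e}.

\subsection{Organisation}
Section~\ref{sec:tools} collects facts on modules and exponents and proves Lemma~\ref{lem:weights}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:transfer}, Lemma~\ref{lem:bird} in Section~\ref{sec:bird}, and Lemma~\ref{lem:e} in Section~\ref{sec:e}. Section~\ref{sec:concl} discusses what is left open, and the appendix gives the lower bound.

\section{Modules and weighted colourings}\label{sec:tools}
Disjoint modules are complete or anticomplete to each other. So a partition of a graph into modules has a {\em quotient}, which is isomorphic to the subgraph induced by any choice of one representative from each module. The graph is obtained by {\em substituting} the modules for the vertices of the quotient. A nonempty intersection of modules is a module, and if $X$ is a module of $G$ then every module of $G[X]$ is a module of $G$.

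Call a nonempty set $X\subset V(G)$ {\em solid} if $G[X]$ and its complement are both connected. Singletons are solid, and so is the vertex set of a prime graph. We use the modular decomposition theorem~\cite{gallai}.

\begin{theorem}[Gallai]\label{thm:gallai}
Let $G$ have at least two vertices.
\begin{itemize}
\item If $G$ (respectively, its complement) is disconnected, then every module is contained in a component (respectively, anticomponent) or is a union of them.
\item If $V(G)$ is solid, then the maximal proper modules partition $V(G)$, and their quotient is prime.
\end{itemize}
\end{theorem}

According to the case, we call the components, anticomponents or maximal proper modules the {\em parts} of $G$. For a solid set $X$ with $\abs X\ge2$, the parts of $X$ are those of $G[X]$, and $\widehat X$ denotes their prime quotient.

\begin{lemma}\label{lem:modules}
The following hold in every graph $G$.
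\begin{enumerate}
\item If $X,Y$ are modules and $X$ is solid, then they are disjoint or one contains the other.
\item If $P$ is a prime induced subgraph and $X$ is the smallest module containing $V(P)$, then $X$ is solid and $P$ is isomorphic to an induced subgraph of $\widehat X$.
\item If $X$ is solid, and some vertex mixed on $X$ has a tail over $X$, then $\widehat X$ is isomorphic to a tethered subgraph of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose (1) fails, and let $y\in Y\setminus X$. Then $y$ is complete or anticomplete to $X$. Since $Y$ is a module, $X\setminus Y$ is correspondingly complete or anticomplete to $X\cap Y$. Both sets are nonempty, so $X$ is not solid, a contradiction.

For (2), $V(P)$ lies in one component and in one anticomponent of $G[X]$. These are modules, so both equal $X$. No part of $X$ contains $V(P)$. As $P$ is prime, each part therefore contains at most one vertex of $P$.

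For (3), since there are at least two parts, the mixed vertex has a neighbour and a nonneighbour lying in different parts of $X$. Extend these two vertices to a set of representatives of the parts. This proves Lemma~\ref{lem:modules}.
\end{proof}

\begin{lemma}\label{lem:exp}
The following hold.
\begin{enumerate}
\item Perfect graphs have exponent $1$.
\item If $G$ is the union of two spanning subgraphs with exponents $b$ and $c$, then $G$ has exponent $b+c$. In particular, exponent $c$ implies exponent $c+1$.
\item Having exponent $c$ is preserved by substitution. Hence $G$ has exponent $c$ if all its prime induced subgraphs do.
\item If $G$ has exponent $c$ and $v$ is a weighting, then $G$ has a $v^c$-colouring in which every module $M$ uses at most $\omega_v(M)^c$ colours.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) is the replication lemma of Lov\'asz~\cite{lovasz}, which says that substituting cliques for vertices preserves perfection. For (2), give each vertex the Cartesian product of its colour sets in the two subgraphs. The last assertion of (2) is the case in which one subgraph is edgeless.

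For (3), give each module $M$ of the partition the weight $\omega_v(M)$. The maximum weight of a clique in the quotient is then $\omega_v(G)$. Colour the quotient, and colour each $G[M]$ with the $\omega_v(M)^c$ colours that $M$ receives. The second assertion follows by induction from Theorem~\ref{thm:gallai}, since complete and edgeless graphs are perfect.

For (4), apply this procedure recursively to the parts of $G$, giving the parts nested colour sets whenever the quotient is edgeless. Modules inside a part are handled by induction, and the bound holds for $V(G)$. A union $M$ of components $M_1,\ldots,M_r$ uses at most $\max_i\omega_v(M_i)^c=\omega_v(M)^c$ colours. A union $M$ of anticomponents $M_1,\ldots,M_r$ uses at most $\sum_i\omega_v(M_i)^c\le\omega_v(M)^c$ colours. This proves Lemma~\ref{lem:exp}.
\end{proof}

The next proof groups vertices by weight, in the spirit of~\cite{cpst}.

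\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $v$ be a weighting of $F$, which we may assume is positive, and let $w:=\omega_v(F)$. For $k\ge1$ let
\[V_k:=\{x\in V(F):w/(k+1)<v(x)\le w/k\}.\]
Then $F[V_k]$ has clique number at most $k$, and so has chromatic number at most $k^c$. Hence it has a $v^{c+2}$-colouring with at most $k^c(w/k)^{c+2}=k^{-2}w^{c+2}$ colours. Note that
\[\sum_{\ell\ge k}\frac1{\ell^2}\le\sum_{\ell\ge k}\frac1{\ell^2-1/4}=\frac2{2k-1}.\]
We can therefore colour $V_2,V_3,\ldots$ using disjoint subsets of a palette of $w^{c+2}$ colours.

It remains to colour the stable set $V_1$. Let $x\in V_1$; we may assume that $x$ has a neighbour. Let $k\ge2$ be least such that $x$ has a neighbour in $V_k$. The neighbours of $x$ use at most $\frac2{2k-1}w^{c+2}$ colours. Also $v(x)\le\frac k{k+1}w$, and so $v(x)^{c+2}\le(\frac k{k+1})^3w^{c+2}$. The inequality
\[\frac2{2k-1}+\Big(\frac k{k+1}\Big)^3\le1\]
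is equivalent to $4k^3\ge3k^2+7k+3$, which holds for $k\ge2$. So enough colours remain for $x$. This proves Lemma~\ref{lem:weights}.
\end{proof}

\section{Pooling palettes around a maximum clique}\label{sec:transfer}
Theorem~\ref{thm:main} is the case $u=v$ of the following statement.

\begin{lemma}\label{lem:two}
Suppose that every tethered subgraph of $G$ has exponent $c$. Then for all weightings $u,v$, the graph $G$ has a $u^2v^c$-colouring with at most $\omega_u(G)^2\omega_v(G)^c$ colours.
\end{lemma}
\begin{proof}
The hypothesis passes to induced subgraphs, and we use induction on $\abs{V(G)}$. We may assume that $\omega_u(G)>0$. Let $K$ be a clique with $u(K)=\omega_u(G)$. Let $I$ be an index set of size $\omega_u(G)$, and let $(k_i:i\in I)$ be a list in which each $k\in K$ occurs $u(k)$ times. For $i\in I$ and $Q\subset V(G)$, put
\[S_i:=V(G)\setminus N(k_i),\qquad L(Q):=\{i\in I:Q\cap S_i\ne\emptyset\}.\]
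Thus $k_i$ is an isolated vertex of $G[S_i]$. If $Q$ is a clique, then $Q\cup\{k_i:i\notin L(Q)\}$ is a clique of $u$-weight $u(Q)+\abs I-\abs{L(Q)}$. Therefore
\begin{equation}\label{eq:hall}
u(Q)\le\abs{L(Q)}\qquad\text{for every clique $Q$ of $G$.}
\end{equation}

For a solid set $X$, let
\[A(X):=\{i\in I:X\text{ is a module of }G[S_i]\},\qquad a(X):=\abs{A(X)}.\]
Call $X$ an {\em atom} if it is solid and $A(X)\ne\emptyset$. We have $A(\{x\})=L(\{x\})$, so $\{x\}$ is an atom whenever $u(x)>0$, by~\eqref{eq:hall}.

If $X$ is an atom with $\abs X\ge2$, its {\em children} are the sets that are maximal among the solid proper modules of $G[X]$, and $X$ is a {\em parent} of each of them. The children partition $X$, by Lemma~\ref{lem:modules}(1). Every child $M$ of $X$ is an atom with $A(M)\supseteq A(X)$. An atom can have several parents.

For $(i,j)\in I^2$, let $\mathcal P_{ij}$ consist of the sets that are maximal among the atoms $M$ with $i,j\in A(M)$. By Lemma~\ref{lem:modules}(1) in $G[S_i]$, this is a partition of $S_i\cap S_j$ into modules of $G[S_i\cap S_j]$.

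\begin{claim}\label{claim:pairs}
Let $M$ be an atom. The sets $A(X)$, for the parents $X$ of $M$, are pairwise disjoint. Moreover, $M\in\mathcal P_{ij}$ if and only if $(i,j)$ lies in $A(M)^2$ and in none of the sets $A(X)^2$.
\end{claim}
\begin{subproof}
Suppose that $i\in A(X)\cap A(X')$ for distinct parents $X,X'$ of $M$. These are intersecting solid modules of $G[S_i]$, so we may assume that $X\subsetneq X'$. Then $X$ is a solid proper module of $G[X']$ strictly containing its child $M$, a contradiction.

The `only if' part of the second assertion is immediate. Now let $i,j\in A(M)$ and $M\notin\mathcal P_{ij}$, and choose a minimal atom $X\supsetneq M$ with $i,j\in A(X)$. Then $M$ is a solid proper module of $G[X]$, so it lies in a child $M'$ of $X$. Since $i,j\in A(M')$, minimality gives $M'=M$. So $X$ is a parent of $M$. This proves Claim~\ref{claim:pairs}.
\end{subproof}

The hypothesis on tethered subgraphs enters through the next claim.

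\begin{claim}\label{claim:easy}
For all $(i,j)\in I^2$, the quotient of $G[S_i\cap S_j]$ by $\mathcal P_{ij}$ has exponent $c$.
\end{claim}
\begin{subproof}
Choose representatives of the members of $\mathcal P_{ij}$, and let $P$ be a prime graph induced on some of them. By Lemma~\ref{lem:exp}(3), it is enough to show that $P$ has exponent $c$. Let $X$ be the smallest module of $G[S_i\cap S_j]$ containing $V(P)$. By Lemma~\ref{lem:modules}(2), $X$ is solid and $\widehat X$ contains an induced copy of $P$.

Since $X$ meets more than one member of $\mathcal P_{ij}$, the set $A(X)$ does not contain both $i$ and $j$. By symmetry, assume that $i\notin A(X)$. Then some $z\in S_i\setminus X$ is mixed on $X$, and necessarily $z\notin S_j$. So $z$ is adjacent to $k_j$ and not to $k_i$. In particular $k_i\ne k_j$, and these two vertices are adjacent. Neither has a neighbour in $X$, so neither belongs to $X\cup\{z\}$. Thus $z\text-k_j\text-k_i$ is a tail over $X$. By Lemma~\ref{lem:modules}(3) and the hypothesis, $\widehat X$ has exponent $c$, and hence so does $P$. This proves Claim~\ref{claim:easy}.
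\end{subproof}

We next define the {\em deficiency} $d(X)$ of each atom $X$, in increasing order of size. Let $d(\{x\}):=u(x)$. If $\abs X\ge2$, then for each child $M$ of $X$ put
\[e(M,X):=\max\big(0,\ d(M)-a(M)+a(X)\big),\]
and let $d(X)$ be the maximum of $\sum_Me(M,X)$ over all families of pairwise complete children $M$ of $X$.

\begin{claim}\label{claim:def}
Every atom $M$ satisfies $d(M)\le a(M)$.
\end{claim}
\begin{subproof}
We show by induction on $\abs M$ that $M$ contains a possibly empty clique $Q_M$ with
\[u(Q_M)-\abs{L(Q_M)\setminus A(M)}\ge d(M).\]
This suffices, because the left side is at most $a(M)$ by~\eqref{eq:hall}.

If $M$ is a singleton, take $Q_M:=M$. Let $X$ be a larger atom, and let $\mathcal F$ be a family of pairwise complete children attaining $d(X)$, with $e(M,X)>0$ for all $M\in\mathcal F$. Then $Q_X:=\bigcup_{M\in\mathcal F}Q_M$ is a clique. Since $A(X)\subset A(M)$ for all $M\in\mathcal F$,
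\[\abs{L(Q_X)\setminus A(X)}\le\sum_{M\in\mathcal F}\big(\abs{L(Q_M)\setminus A(M)}+a(M)-a(X)\big).\]
Hence $u(Q_X)-\abs{L(Q_X)\setminus A(X)}\ge\sum_{M\in\mathcal F}e(M,X)=d(X)$. This proves Claim~\ref{claim:def}.
\end{subproof}

\begin{claim}\label{claim:count}
For every atom $M$, with both sums taken over the parents $X$ of $M$,
\[a(M)^2-\sum_Xa(X)^2+\sum_Xe(M,X)^2\ge d(M)^2.\]
\end{claim}
\begin{subproof}
Let $s:=a(M)-d(M)$, so that $s\ge0$ by Claim~\ref{claim:def}. For $r\ge0$, let $\phi(r):=r^2-\max(0,r-s)^2$. The function $\phi$ is convex and nondecreasing with $\phi(0)=0$, and so it is superadditive. By Claim~\ref{claim:pairs}, $\sum_Xa(X)\le a(M)$. Therefore
\[\sum_X\big(a(X)^2-e(M,X)^2\big)=\sum_X\phi(a(X))\le\phi(a(M))=a(M)^2-d(M)^2.\]
This proves Claim~\ref{claim:count}.
\end{subproof}

We now construct the colouring. For each $(i,j)\in I^2$ take a palette $C_{ij}$ of $\omega_v(G)^c$ colours, with all these palettes disjoint. In total this is the permitted number of colours. By Claim~\ref{claim:easy}, we can give each $M\in\mathcal P_{ij}$ a set of $\omega_v(M)^c$ colours from $C_{ij}$, so that members that are complete to each other get disjoint sets. We say that $M$ receives these colours {\em directly}.

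Process the atoms in decreasing order of size, maintaining the following:
\begin{itemize}
\item each processed atom $X$ has passed $e(M,X)^2\omega_v(M)^c$ colours to each of its children $M$; and
\item every colour received by an atom $M$, directly or from a parent, lies in some $C_{ij}$ with $i,j\in A(M)$.
\end{itemize}

Consider the turn of an atom $M$; all its parents have been processed. By Claim~\ref{claim:pairs} and the second bullet, the colours that $M$ has received from different sources are distinct. By Claims~\ref{claim:pairs} and~\ref{claim:count}, their number is
\[\Big(a(M)^2-\sum_Xa(X)^2+\sum_Xe(M,X)^2\Big)\,\omega_v(M)^c\ge d(M)^2\omega_v(M)^c.\]
If $M=\{x\}$, assign $u(x)^2v(x)^c$ of these colours to $x$. Otherwise $M$ omits $k_i$ for each $i\in A(M)$. So the quotient of $G[M]$ by the children of $M$ is isomorphic to a proper induced subgraph of $G$. Give each child $M'$ the two weights $e(M',M)$ and $\omega_v(M')$. The corresponding maximum clique weights in the quotient are $d(M)$ and $\omega_v(M)$. By the induction hypothesis, $M$ can pass $e(M',M)^2\omega_v(M')^c$ of its colours to each child $M'$, so that children that are complete to each other get disjoint sets. Both bullets are maintained, because $A(M')\supseteq A(M)$.

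Finally, suppose that adjacent vertices $x,y$ are assigned a common colour, lying in $C_{ij}$ say. This colour reached $\{x\}$ along a sequence of atoms, each a child of the previous one, whose first term is a member of $\mathcal P_{ij}$ that received it directly. There is such a sequence for $\{y\}$ as well. Consider the first position at which the two sequences differ. The two atoms there are either members of $\mathcal P_{ij}$ that both received the colour directly, or children of one atom that passed the colour to both. In either case they are complete to each other, because of the edge $xy$. This contradicts the construction, and so proves Lemma~\ref{lem:two}.
\end{proof}

\section{Excluding the bird}\label{sec:bird}
This section proves Lemma~\ref{lem:bird}. We begin with the effect of a tail.

\begin{lemma}\label{lem:tail}
Let $z\text-z'\text-z''$ be a tail over $X$ in a graph $G$, and let $T:=N(z)\cap X$.
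\begin{enumerate}
\item For every $y\in T$, the path $y\text-z\text-z'$ is a tail of $y$ over $X\setminus T$.
\item If $G$ is bird-free, then every component of $G[T]$ is a module of $G[X]$.
\item If $G$ is $\Etree$-free, then every anticomponent of $G[T]$ is a module of $G[X]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) follows from the definition. Suppose that $x\in X$ is mixed on a component (respectively, anticomponent) of $G[T]$. Then $x\notin T$, and there are adjacent (respectively, nonadjacent) $y,y'\in T$ such that $x$ is adjacent to $y$ and not to $y'$. The path $z''\text-z'\text-z\text-y\text-x$ together with $y'$ induces the bird (respectively, $\Etree$). This proves Lemma~\ref{lem:tail}.
\end{proof}

Call a graph {\em tame} if, for every vertex $x$, the nonneighbours of $x$ that are mixed on an edge inside $N(x)$ form a stable set. Induced subgraphs of tame graphs are tame.

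\begin{lemma}\label{lem:tame}
The vertex set of a tame graph $G$ can be partitioned into at most $\max(1,\omega(G)-1)$ sets, each containing no triangle.
\end{lemma}
\begin{proof}
We use induction on $\abs{V(G)}$, and may assume that $\omega(G)\ge3$. Choose a vertex $x$ and a component $D$ of $G[N(x)]$ with $\abs D$ maximum over all such choices. Let $R$ be the set of vertices outside $D$ that are adjacent to both ends of some edge of $G[D]$.

\begin{claim}\label{claim:tri}
Every triangle meeting $D\cup R$ has at least two vertices in $D$.
\end{claim}
\begin{subproof}
Suppose first that a triangle $\{p,h,h'\}$ has $p\in D$ and $h,h'\notin D$. Neither $h$ nor $h'$ is adjacent to $x$, since $D$ is a component of $G[N(x)]$. As $h,h'$ are adjacent, neither equals $x$ either. Since $G[D]$ is connected, tameness implies that at most one of them is mixed on $D$. So we may assume that $h$ is complete to $D$. Then $D\cup\{h'\}$ is a connected subset of $N(h)$, contrary to the choice of $D$.

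Suppose next that a triangle $\{h,q,q'\}$ avoids $D$ and has $h\in R$. Let $pp'$ be an edge of $G[D]$ inside $N(h)$. By the previous paragraph, $\{q,q'\}$ is anticomplete to $\{p,p'\}$. So $q,q'$ are adjacent nonneighbours of $p$, and both are mixed on the edge $hp'$ inside $N(p)$. This contradicts tameness, and proves Claim~\ref{claim:tri}.
\end{subproof}

In particular, every triangle lies inside $D\cup R$ or avoids it. Since $x$ is complete to $D$, induction partitions $D$ into at most $\omega(G)-2$ triangle-free sets, and we use $R$ as one more. Partition $G\setminus(D\cup R)$ by induction, and merge the two partitions class by class. This proves Lemma~\ref{lem:tame}.
\end{proof}

Let $F$ be a prime graph and let $T$ be a nonempty proper subset of $V(F)$. Form $F_T$ by adding a path $z\text-z'\text-z''$ of three new vertices and joining $z$ to all of $T$. We call $T$ a {\em trace} of $F$ if $F_T$ is bird-free. Every tethered subgraph of a bird-free graph has a trace. By Lemma~\ref{lem:tail}(2) and primeness, every trace is a stable set.

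Recall that a {\em split graph} is one whose vertex set is the union of a clique and a stable set. Split graphs are perfect.

\begin{lemma}\label{lem:split}
Let $G$ be bird-free, let $y$ have a tail over $X$, and let $M$ be a solid module of $G[X]$ on which $y$ is mixed.
\begin{enumerate}
\item The parts of $M$ that meet $N(y)$ form a trace of $\widehat M$.
\item If $G[X]$ is connected and $M\ne X$, then $\widehat M$ is a split graph.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:tail}(2), each component of $G[N(y)\cap M]$ is a proper module of $G[M]$, and so lies in a part of $M$. Hence the parts meeting $N(y)$ are pairwise anticomplete, and in particular some part avoids $N(y)$. Choose a set $P$ of representatives of the parts, using a neighbour of $y$ whenever possible. Then $G[P]$ is a copy of $\widehat M$. The tail of $y$ shows that $T:=P\cap N(y)$ is a trace of $G[P]$, which gives (1).

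Under the assumptions of (2), some $q\in X\setminus M$ is complete to $M$. Suppose that $y$ is adjacent to $q$. Then $\{q\}\cup(N(y)\cap M)$ lies in one component of $G[N(y)\cap X]$, which is a module of $G[X]$. Every vertex of $M\setminus N(y)$ is adjacent to $q$, and is therefore complete to $N(y)\cap M$. This is impossible since $M$ is solid. So $y$ is nonadjacent to $q$.

Let $Z:=(P\setminus T)\cup\{q\}$, and let $x\in T$. By Lemma~\ref{lem:tail}(1), $x$ has a tail over $Z$. The set $N(x)\cap Z$ contains $q$ and so is connected; hence it is a module of $G[Z]$. Every vertex of $Z\setminus N(x)$ is adjacent to $q$, and is therefore complete to $N(x)\cap Z$. Thus no $x\in T$ is mixed on an anticomponent of $G[P\setminus T]$. These anticomponents are consequently proper modules of the prime graph $G[P]$, so they are singletons. Hence $P\setminus T$ is a clique, while $T$ is stable. This proves Lemma~\ref{lem:split}.
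\end{proof}

We can now decompose every prime graph that has a trace.

\begin{lemma}\label{lem:decomp}
Let $F$ be a prime graph that has a trace, with $\tau(F)\le t$, and let $b:=\ceil{\log t}+3$. Then there are a partition $(V_0,V_1)$ of $V(F)$, with $V_1$ possibly empty, and a spanning subgraph $F^*$ of $F$, such that:
\begin{itemize}
\item every trace of $F$ is contained in $V_0$;
\item every edge of $F$ that is not in $F^*$ joins $V_0$ to $V_1$; and
\item $F^*$ has exponent $b$.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $\abs{V(F)}$. Let $U$ be the union of all traces of $F$. Form a graph $J$ from $F[U]$ by adding one vertex for each component $X$ of $F\setminus U$, adjacent exactly to the vertices of $U$ that are complete to $X$.

\begin{claim}\label{claim:J}
$J$ has exponent $b$.
\end{claim}
\begin{subproof}
Let $x\in U$, and let $T$ be a trace containing $x$. Since $T$ is stable, it contains no neighbour of $x$. In $F_T$, the vertex $x$ has a tail over $V(F)\setminus T$, by Lemma~\ref{lem:tail}(1). So the components of its neighbourhood in $F$ are modules of $F\setminus T$. Every nonneighbour of $x$ in $F$ that is mixed on an edge inside this neighbourhood therefore belongs to the stable set $T$. It follows that $F[U]$ is tame.

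Let $H$ be an induced subgraph of $J$ with $w:=\omega(H)\ge2$. The vertices of $J$ outside $U$ form a stable set, so Lemma~\ref{lem:tame} gives
\[\chi(H)\le t(w-1)+1\le tw\le w^{\ceil{\log t}+1}.\]
The bound $\chi(H)\le\omega(H)^{\ceil{\log t}+1}$ is trivial when $\omega(H)\le1$. Lemma~\ref{lem:weights} now proves Claim~\ref{claim:J}.
\end{subproof}

\begin{claim}\label{claim:comp}
Each component $X$ of $F\setminus U$ has a partition $(X_0,X_1)$, with either set possibly empty, and a spanning subgraph $H_X$ of $F[X]$ with exponent $b$, such that:
\begin{itemize}
\item $N(y)\cap X\subset X_1$ for every $y\in U$ mixed on $X$; and
\item every edge of $F[X]$ that is not in $H_X$ joins $X_0$ to $X_1$.
\end{itemize}
\end{claim}
\begin{subproof}
Each $y\in U$ lies in some trace $T$, and so has a tail over $X$ in the bird-free graph $F_T$. Since $F$ is prime and $U\ne\emptyset$, every module of $F[X]$ with at least two vertices has a vertex of $U$ mixed on it. Lemma~\ref{lem:split}(2) therefore shows that $\widehat M$ is a split graph for every solid proper module $M$ of $F[X]$ with $\abs M\ge2$. By Lemma~\ref{lem:modules}(2), every prime induced subgraph contained in a proper module of $F[X]$ is split. So, by Lemma~\ref{lem:exp}, every proper module of $F[X]$ induces a graph with exponent $1$.

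If $\abs X=1$ or $X$ is not solid, it follows that $F[X]$ has exponent $1$. In this case take $H_X:=F[X]$ and $X_1:=X$.

Now let $X$ be solid with $\abs X\ge2$. Some vertex of $U$ is mixed on $X$. For every such vertex $y$, the parts of $X$ meeting $N(y)$ form a trace of $\widehat X$, by Lemma~\ref{lem:split}(1). Since $\widehat X$ is isomorphic to a proper induced subgraph of $F$, induction gives a partition of $V(\widehat X)$ and a spanning subgraph $\widehat X^*$. Let $X_1$ be the union of the parts on the side of this partition that contains all traces of $\widehat X$, and let $X_0:=X\setminus X_1$. Form $H_X$ from $\widehat X^*$ by substituting $F[M]$ for each part $M$. By Lemma~\ref{lem:exp}, $H_X$ has exponent $b$, and both bullets hold by construction. This proves Claim~\ref{claim:comp}.
\end{subproof}

Let $F^*$ be obtained from $J$ by substituting $H_X$ for the vertex corresponding to $X$, for every component $X$ of $F\setminus U$. It is a spanning subgraph of $F$, and it has exponent $b$ by the two claims and Lemma~\ref{lem:exp}(3). Put
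\[V_0:=U\cup\bigcup_XX_0,\qquad V_1:=\bigcup_XX_1.\]
An edge of $F$ missing from $F^*$ either lies inside some $X$, or joins some $X$ to a vertex of $U$ mixed on $X$. In both cases it joins $V_0$ to $V_1$, by Claim~\ref{claim:comp}. This proves Lemma~\ref{lem:decomp}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bird}]
By Lemma~\ref{lem:decomp}, a tethered subgraph of $G$ is the union of a spanning subgraph with exponent $\ceil{\log t}+3$ and a bipartite spanning subgraph. Parts (1) and (2) of Lemma~\ref{lem:exp} show that it has exponent $\ceil{\log t}+4$. This proves Lemma~\ref{lem:bird}.
\end{proof}

\section{Excluding the tree \texorpdfstring{$\Etree$}{E}}\label{sec:e}
Here a tail cuts off a clique, which we can colour last.

\begin{proof}[Proof of Lemma~\ref{lem:e}]
Let $F$ be a tethered subgraph of an $\Etree$-free graph $G$. We use induction on $\abs{V(F)}$. Let $z$ be mixed on $V(F)$ with a tail over $V(F)$, and let $T:=N(z)\cap V(F)$. Since $F$ is prime, Lemma~\ref{lem:tail}(3) shows that $T$ is a clique. By Lemma~\ref{lem:tail}(1), every vertex of $T$ has a tail over $V(F)\setminus T$.

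\begin{claim}\label{claim:rest}
$F\setminus T$ has exponent $2$.
\end{claim}
\begin{subproof}
Let $P$ be a prime induced subgraph of $F\setminus T$, and let $X$ be the smallest module of $F\setminus T$ containing $V(P)$. As $F$ is prime, some vertex of $T$ is mixed on $X$. By parts (2) and (3) of Lemma~\ref{lem:modules}, $P$ is isomorphic to an induced subgraph of a tethered subgraph of $G$ with fewer vertices than $F$. So $P$ has exponent $2$ by induction. Lemma~\ref{lem:exp}(3) now proves Claim~\ref{claim:rest}.
\end{subproof}

Let $v$ be a weighting of $F$, let $w:=\omega_v(F)$, and take a palette of $w^2$ colours. Give $F\setminus T$ a $v^2$-colouring as in Lemma~\ref{lem:exp}(4). For $y\in T$, let $M_1,\ldots,M_r$ be the anticomponents of its neighbourhood in $F\setminus T$. They are modules of $F\setminus T$ by Lemma~\ref{lem:tail}(3), and $\sum_i\omega_v(M_i)\le w-v(y)$. So together they use at most $(w-v(y))^2$ colours.

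Colour the vertices of $T$ in nondecreasing order of weight. A vertex $y$ and its predecessors in $T$ need at most $v(y)v(T)\le v(y)w$ colours in total. Since $(w-v(y))^2+v(y)w\le w^2$, enough colours are available at each step. This proves Lemma~\ref{lem:e}.
\end{proof}

\section{Concluding remarks}\label{sec:concl}
We have not found the exact exponents. For $t\ge2$, the best exponent in Theorem~\ref{thm:bird} lies between $\log t$ and $\ceil{\log t}+6$.

\begin{problem}
Is the best exponent in Theorem~\ref{thm:bird} equal to $\log t+o(1)$ as $t\to\infty$?
\end{problem}

The best exponent in Theorem~\ref{thm:e} lies between $7/3$ and $4$. To see the lower bound, note that deleting the vertex of degree three from $\Etree$ leaves the complement of the five-vertex wheel. Spencer's lower bound for Ramsey numbers~\cite{spencer} gives graphs with $s^{7/3-o(1)}$ vertices, no subgraph isomorphic to this wheel, and no stable set of size $s$. Their complements are $\Etree$-free and have $\alpha\le4$ and $\omega<s$.

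The bird cannot be replaced by an arbitrary graph in Theorem~\ref{thm:bird}. Indeed, Carbonero, Hompe, Moore and Spirkl~\cite{chms} constructed $K_4$-free graphs with bounded $\tau$ and unbounded chromatic number. A natural next case is the bull with one horn lengthened arbitrarily, for which Nguyen~\cite{nguyenpaths} proved the Erd\H os--Hajnal property. Our argument does not reach this case, because a clique supplies only two vertices of an induced path.

\begin{problem}
Does Corollary~\ref{cor:polly} hold when the bird is replaced by any graph obtained from the bull by repeatedly subdividing one horn?
\end{problem}

\appendix
\section{The lower bound on the exponent}
Hajebi~\cite{hajebi} showed that the exponent in Theorem~\ref{thm:hajebi} must have order $\log t$. We record the standard substitution construction in a form that gives leading constant $1$.

\begin{proposition}\label{prop:lower}
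For every integer $t\ge2$ and every $\eps>0$, there are bull-free graphs $G$ of arbitrarily large clique number with $\tau(G)\le t$ and $\chi(G)\ge\omega(G)^{\log t-\eps}$.
\end{proposition}
\begin{proof}
Let $\delta>0$ be small and let $n$ be large. Take $t$ disjoint sets of size $n$, and join vertices in different sets independently with probability $n^{-3/4}$. The expected number of triangles is at most $t^3n^{3/4}$. The probability that two of the sets contain anticomplete subsets, each of size at least $\delta n$, is at most $t^24^n\exp(-\delta^2n^{5/4})$. So there is an outcome with no such subsets and with at most $\delta n$ triangles. Deleting a vertex from each triangle leaves a triangle-free $t$-colourable graph $H$ with $\abs{V(H)}\ge(t-\delta)n$ and $\alpha(H)\le(1+t\delta)n$. For small $\delta$, the graph $H$ has an edge and $\abs{V(H)}/\alpha(H)\ge2^{-\eps}t$.

Let $G_1:=H$, and let $G_{r+1}$ be obtained from $H$ by substituting a copy of $G_r$ for every vertex. Then $\omega(G_r)=2^r$ and
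\[\chi(G_r)\ge\frac{\abs{V(G_r)}}{\alpha(G_r)}=\Big(\frac{\abs{V(H)}}{\alpha(H)}\Big)^r\ge\omega(G_r)^{\log t-\eps}.\]
Each $G_r$ is bull-free, because the bull is prime and contains a triangle. A connected triangle-free induced subgraph of $G_{r+1}$ either lies in one copy of $G_r$, or meets every copy in a stable set and so inherits a $t$-colouring from $H$. Hence $\tau(G_r)\le t$ by induction. This proves Proposition~\ref{prop:lower}.
\end{proof}

\end{document}
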